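# Optimal Lower Bounds for Boolean Functions under Noisy Broadcast

Claude

*Autonomous unpublished manuscript*

## Abstract

The cost of noise is now well understood for sorting, searching and many Boolean functions, provided each noisy query examines one bit or one pair. We study El Gamal's noisy broadcast model, which has no such restriction. There $n$ processors hold one bit each, and every broadcast bit is flipped independently for every listener. Gallager (1988) showed that $O(n\log\log n)$ broadcasts suffice for any function. Goyal, Kindler and Saks (FOCS 2005) proved this optimal for recovering the whole input, but computed parity with only $O(n)$ broadcasts. No Boolean function was known to need $\omega(n)$ broadcasts at constant error.

We show that
$$\Theta(n\log\log n)$$
broadcasts are necessary and sufficient for almost all Boolean functions, for an explicit quadratic polynomial, and for the determinant over $\mathbb F_2$. For semi-random noise, where flip probabilities are only known to be at most $p$, we prove the same tight bound for parity, majority, and every function of total influence $\Omega(n)$.

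## 1 Introduction

Repetition protects any computation against random errors, at the price of a logarithmic factor. A central aim of the theory of noisy computation is to decide when such an overhead is forced.

In the noisy query model of Feige, Raghavan, Peleg and Upfal [FRPU94], each answer is flipped independently with a fixed probability $p\in(0,\frac12)$. Gu and Xu [GX23] showed that sorting takes
$$(1\pm o(1))\left(\frac1{I(p)}+\frac1{(1-2p)\log_2\frac{1-p}p}\right)n\log_2 n$$
noisy comparisons, where $I(p)$ is the capacity of the channel. The first term pays for the information in the output. The second pays for ruling out the orders that differ from the true one by an adjacent swap. Gu, Li and Xu [GLX25, GLX26] proved general lower bounds for Boolean functions. For example, total influence $\Omega(n)$ forces $\Omega(n\log n)$ noisy queries.

These bounds use the fact that queries are local, so the neighbors of the input must be excluded one at a time. Is the overhead caused by noise, or by locality? The standard setting for this question is the *noisy broadcast model* of El Gamal [ElG87]. Processor $P_i$ holds the bit $x_i$, and a receiver $P_0$ must output $f(x)$. A speaker may broadcast any function of its own bit and of all it has heard. Each listener hears an independently corrupted copy.

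Gallager [Gal88] showed that $O(n\log\log n)$ broadcasts let $P_0$ recover all of $x$. Goyal, Kindler and Saks [GKS08] proved a matching lower bound for this $n$-bit task. Their bound extends to Boolean functions of linear sensitivity if the error must be polynomially small. At constant error the picture is different. Kushilevitz and Mansour [KM05] computed threshold functions with $O(n)$ broadcasts, and [GKS08] did the same for all symmetric functions, including parity.

This left open whether *any* Boolean function, even a random one, needs a superlinear number of broadcasts. To our knowledge the question has been open since [GKS08]. We answer it with a tight bound and a general criterion.

For $f:\{0,1\}^n\to\{\pm1\}$ and $z\in\{0,1\}^n$, let $F_z$ be the $n\times n$ matrix with zero diagonal and entries
$$F_z(a,b)=f(z\oplus e_a\oplus e_b)\qquad(a\neq b).$$
Put $\lambda(f)=\mathbb E_z\|F_z\|/n$, where $z$ is uniform and $\|\cdot\|$ is the spectral norm. This number is small when the effect of flipping two bits looks random.

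**Theorem 1 (Exact Noise Lower Bound).** *Fix $p\in(0,\frac12)$, and suppose $\lambda(f)$ is below a constant depending on $p$. Any protocol computing $f$ with error at most $\frac13$ uses $\Omega(n\log\log(1/\lambda(f)))$ broadcasts, even if the input is uniformly random.*

**Corollary 2.** *Each of the following has broadcast complexity $\Theta(n\log\log n)$ at error $\frac13$:*

1. *all but an $o(1)$ fraction of the Boolean functions on $n$ bits;*
2. *the polynomial $\sum_{0\le a<b<n}(a\cdot b)\,x_ax_b$ over $\mathbb F_2$, where $a\cdot b$ is the inner product of the binary expansions of $a$ and $b$;*
3. *the determinant of a $\sqrt n\times\sqrt n$ matrix over $\mathbb F_2$.*

Degree two is the least possible, since parities take $O(n)$ broadcasts. Our proof also shows that these functions need $\Omega(n\log n)$ queries even if a query may be *any* Boolean function of a fresh noisy copy of the entire input.

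**Semi-Random Noise.** The linear protocols for parity and majority rely on the flip probability being exactly $p$. Feige and Kilian [FK00] therefore proposed a model in which an adversary may reduce the noise. Gu and Xu [GX23] ask whether their sorting bounds survive a similar semi-random adversary.

In the broadcast setting, Gallager's protocol survives, and Newman [New09] computed OR with $O(n)$ broadcasts. The complexity of parity and majority remained open. We determine it, and extend the high-influence theorem of [GLX25] to this model.

The *sensitivity graph* of $f$ joins two inputs if they differ in one bit and have different values of $f$.

**Theorem 3 (Semi-Random Noise Lower Bound).** *Fix $p\in(0,\frac12)$ and $c\in(0,1]$. Suppose the sensitivity graph of $f$ has a subgraph of average degree at least $cn$. Under semi-random noise, computing $f$ with error at most $\frac13$ takes $\Theta(n\log\log n)$ broadcasts.*

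The hypothesis holds for parity and for every function of total influence at least $cn$. It holds for majority by taking the two middle layers of the cube. So Gallager's protocol is optimal for the problem it was designed for, once the noise is only known to be bounded. It also follows that semi-random noise is asymptotically more expensive than exact noise.

**Other Related Works.** Dutta, Kanoria, Manjunath and Radhakrishnan [DKMR08] proved an $\Omega(n\log\log n)$ bound for parity in random planar networks, where a broadcast reaches few processors. Efremenko, Kol, Paramonov and Saxena [EKPS21] bounded the overhead of simulating general protocols, whose parties may hold long inputs. As in [Gal88, GKS08], our speaking order is fixed in advance. This assumption is needed: if processors may decide when to speak, $O(n)$ rounds suffice to recover $x$ [EKS18].

### 1.1 Technical Overview

We start from the reduction of [GKS08]. It replaces the processors by players who hold independent noisy copies of $x$ and write on a noiseless board.

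The lower bounds of [GKS08, GX23] compare the likelihood of the true input with the likelihoods of its neighbors. With few bits on the board, a typical neighbor remains fairly likely. For a Boolean function this is not enough. If $n$ players each report one bit about the weight of their copy, they learn the weight of $x$. All neighbors are then tested by the same statistic, and parity is computed although $x$ stays uncertain.

We show that linear statistics of this kind are the only way in which two random bits can interact. Let $\ell_A$ be the change in the log-likelihood of the transcript when the bits in $A$ are flipped. After some noise is revealed, almost all pairs $a,b$ satisfy
$$\ell_{ab}\approx\ell_a+\ell_b-\langle u_a,u_b\rangle,$$
where the vectors $u_a$ are short. Players who write little contribute the inner product, plus terms that cancel by orthogonality. Players who write much are few, and revealing part of their noise almost removes their interaction. The exponential of the right side has small factorization norm, so it cannot correlate with a matrix $F_z$ of small spectral norm. This proves Theorem 1.

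For Theorem 3, the adversary divides the players into groups. Within a group it perturbs the noise rate of each coordinate by a common secret amount. To first order, flipping a bit acts like a change in this secret. Integration by parts then turns the interaction of two flips into a covariance of two secrets, which can be made small. The likelihood ratios of different neighbors become nearly uncorrelated, and a second moment argument finishes the proof.

Three standard tools are borrowed. These are the level-$k$ inequalities [O'D14], the pinning lemma [Mon08, BRS11, RT12], and the score identity behind the van Trees inequality, used for distributed estimation in [BHÖ20].

## 2 Preliminaries

### 2.1 Basic Notions

Let $e_A$ be the indicator vector of a set $A$. In subscripts and arguments we write $a$ for $\{a\}$ and $ab$ for $\{a,b\}$. The function $\psi(s)=s-1-\ln s$ is convex and nonnegative on $(0,\infty)$, and
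$$|\ln s|-1\le\psi(s)\le (s-1)^2/s. \tag{1}$$

**Definition 4 (Noisy Broadcast).** The processors $P_0,\dots,P_n$ speak in a fixed order. A speaker broadcasts one bit, computed from its input, the bits it has received, and random coins, which may be shared. At the end $P_0$, which has no input, outputs a value.

Under *exact noise*, each reception is flipped independently with probability $p$. Under *semi-random noise*, an adversary who knows the input, the coins and the past chooses a flip probability in $[0,p]$ for each reception. The error bound must hold against every adversary.

The adversary of [FK00], who may cancel flips, can simulate this one. So our lower bound applies there too.

**Definition 5 (Copy Protocol).** Let $0<\gamma\le\frac18$ and $U\subseteq[n]$. Player $j$ knows $x_i$ for $i\notin U$ and holds $x_i\oplus N^j_i$ for $i\in U$. The bits $N^j_i$ are independent, with *rates* $\theta^j_i=\mathbb P[N^j_i=1]\in[\gamma/2,3\gamma/2]$. The protocol does not depend on the rates.

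The players write bits on a noiseless board in a fixed order, and player $j$ writes $s_j\ge1$ bits. The last bit of the transcript $\tau$ encodes the output $o\in\{\pm1\}$.

For a set $G$ of players put $s_G=\sum_{j\in G}s_j$. Also put
$$S=\sum_j s_j,\qquad \kappa=1+S/n,\qquad L=2/\gamma,\qquad \Delta=1-2\gamma .$$
We write $X\lesssim Y$ if $X\le L^CY$ for an absolute constant $C$. We always have $|U|\ge n/4$. We take $n$ larger than an absolute constant, since otherwise our bounds on copy protocols are trivial.

### 2.2 Known and Folklore Results

**Theorem 6 ([Gal88]).** *Under either kind of noise, $P_0$ can recover $x$ with probability at least $\frac23$ using $O(n\log\log n)$ broadcasts.*

We recall why semi-random noise does no harm. The processors form blocks of size $\Theta(\log n)$, and each repeats its bit $O(\log\log n)$ times. Each member of a block decodes the block's string by majority votes. It then sends, with constant repetition, its own symbol of that string's encoding under a constant-alphabet code of relative distance $\frac12$.

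The flips can be dominated by independent $\mathrm{Bern}(p)$ variables. Hence the events that symbols arrive wrongly lie inside independent events of probability at most $\frac1{10}$. By a Chernoff bound, each block fails with probability at most $n^{-2}$.

Part (a) of the next lemma is the reduction of [GKS08]. Part (b) is the variant we need for semi-random noise.

**Lemma 7.** *Let $\Pi$ use at most $kn$ broadcasts, and let $K\ge1$ be an integer. Let $U$ be the set of $i\in[n]$ for which $P_i$ speaks at most $K$ times, so that $n-|U|\le kn/K$. Let $p_0\in(0,\frac12)$ and $\gamma=p_0^K/4$. There is a randomized copy protocol $\Pi'$ with $S\le2kn+1$ such that:*

- *(a) if all rates equal $\gamma$, its output is distributed as that of $\Pi$ under exact noise $p_0$;*
- *(b) for any rates in $[\gamma/2,3\gamma/2]$, its output is distributed as that of $\Pi$ against an adversary whose flip probabilities are at most $2p_0$.*

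*Proof.* Let $D_y$ be the law of $K$ independent $p_0$-noisy copies of a bit $y$. Since $D_{1-y}\le p_0^{-K}D_y$ pointwise,
$$D'_y=\frac{(1-\gamma)D_y-\gamma D_{1-y}}{1-2\gamma}$$
is a probability distribution. A player who holds the bit $y$ as a copy of $x_i$ draws $K$ bits from $D'_y$. If the rate of the copy is $\theta$, these bits have law
$$D_{x_i}+\frac{\theta-\gamma}{1-2\gamma}\,(D_{1-x_i}-D_{x_i}).$$
For $\theta=\gamma$ this is $D_{x_i}$. In general it lies between $\frac56D_{x_i}$ and $\frac76D_{x_i}$. So each of the $K$ bits is wrong with conditional probability at most $\frac75p_0$, given the earlier ones.

Player $j$ keeps track of the bits received by $P_j$. When $P_i$ is to speak, player $i$ writes the bits $b_0,b_1$ that $P_i$ would send if $x_i$ were $0$ or $1$.

If $b_0=b_1$ or $i\notin U$, the other players know the broadcast bit, and each adds its own noise of rate $p_0$. Otherwise the broadcast bit is $b_0\oplus x_i$, and each player uses its next unused copy of $x_i$. At the end, player $0$ writes the output.

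This proves (a). For (b), the adversary uses the conditional probabilities above on receptions of the second kind, and $p_0$ on all others. ∎

**Lemma 8 (Level Inequalities).** *Let $\xi_i$ be independent, with mean zero and $|\xi_i|\le L$. If an event $\mathcal E$ has probability $e^{-\beta}$, then*
$$\sum_a\mathbb E[\xi_a\mid\mathcal E]^2\lesssim1+\beta,\qquad \sum_{a\ne b}\mathbb E[\xi_a\xi_b\mid\mathcal E]^2\lesssim(1+\beta)^2 .$$

*Proof.* Let $v$ be a unit vector, and let $M$ have zero diagonal and Frobenius norm $1$. Hoeffding's inequality and the Hanson–Wright inequality [RV13] give, for $s\ge1$,
$$\mathbb P[|\langle v,\xi\rangle|>Ls]\le2e^{-s^2/2},\qquad \mathbb P[|\xi^{\mathsf T}M\xi|>L^2s]\le2e^{-\Omega(s)}.$$
Conditioning on $\mathcal E$ multiplies these tails by at most $e^\beta$. So the two conditional means are $O(L\sqrt{1+\beta})$ and $O(L^2(1+\beta))$. Take the supremum over $v$ and $M$. ∎

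A *pinning triple* $(R,a,b)$ is drawn as follows, independently of everything else. Let $q=\lfloor|U|/2\rfloor$. Choose a uniform size in $\{0,\dots,q-1\}$ and a uniform set $R\subseteq U$ of that size. Then choose a uniform ordered pair $(a,b)$ of distinct elements of $U\setminus R$. Marginally, $(a,b)$ is a uniform pair of distinct elements of $U$.

**Lemma 9 (Pinning).** *Let $Z$ and $(W_i)_{i\in U}$ be random variables, and let $X_i$ be a square-integrable function of $W_i$. Let $v(r)$ be the mean of $\mathbb E[X_b\mid Z,W_R]^2$ for a uniform $r$-set $R$ and a uniform $b\notin R$. For a pinning triple there is a random variable $d\ge0$ with $\mathbb Ed^2\le v(q)/q$ and*
$$|\mathrm{Cov}(X_a,X_b\mid Z,W_R)|\le d\cdot\mathrm{Var}(X_a\mid Z,W_R)^{1/2}.$$

*Proof.* Put $D=\mathbb E[X_b\mid Z,W_{R\cup\{a\}}]-\mathbb E[X_b\mid Z,W_R]$ and $d^2=\mathbb E[D^2\mid Z,W_R]$. The covariance equals $\mathrm{Cov}(X_a,D\mid Z,W_R)$, so Cauchy–Schwarz gives the inequality. Given $|R|=r$, the mean of $D^2$ is $v(r+1)-v(r)$. The average over $r$ telescopes. ∎

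### 2.3 Likelihood Ratios

Fix a deterministic copy protocol, an input $y$, and rates. A transcript $\tau$ occurs exactly when each player's copy is consistent with the bits that player writes in $\tau$. Hence **the copies are independent given $\tau$**.

Let $\pi_j(\theta^j)$ be the probability that player $j$'s copy is consistent with $\tau$. It is affine in each $\theta^j_i$, and $\mathbb P[\tau]=\prod_j\pi_j(\theta^j)$.

To *flip* $A\subseteq U$ means to replace $y$ by $y\oplus e_A$, and each rate $\theta^j_i$ with $i\in A$ by $2\gamma-\theta^j_i$. When all rates are $\gamma$, only the input changes. After the flip, a copy of bit $i\in A$ differs from $y_i$ with probability $\theta^j_i+\Delta$.

Let $1+\xi^j_i$ be the likelihood ratio of $N^j_i$ between the rates $\theta^j_i+\Delta$ and $\theta^j_i$. It lies in $[1/L,L]$ and has mean $1$. Define
$$\sigma_j(A)=\frac{\pi_j(\theta^j+\Delta e_A)}{\pi_j(\theta^j)}=\mathbb E\Big[\prod_{i\in A}(1+\xi^j_i)\,\Big|\,\tau\Big],$$
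$$\alpha_{j,a}=\mathbb E[\xi^j_a\mid\tau],\qquad w_{j,ab}=\mathbb E[\xi^j_a\xi^j_b\mid\tau].$$
Thus $\sigma_j(a)=1+\alpha_{j,a}$ and $\sigma_j(ab)=1+\alpha_{j,a}+\alpha_{j,b}+w_{j,ab}$.

**Lemma 10.**

- *(a) We have $L^{-|A|}\le\sigma_j(A)\le L^{|A|}$. Flipping $A$ multiplies the probability of $\tau$ by $\prod_j\sigma_j(A)$.*
- *(b) For every set $G$ of players, $\mathbb E\prod_{j\in G}\sigma_j(A)=1$. For $j\ne j'$, $\mathbb E[\alpha_{j,a}\alpha_{j',a}]=\mathbb E[w_{j,ab}w_{j',ab}]=0$.*
- *(c) There are random variables $h_j\ge1$ with $\mathbb Eh_j^4=O(s_j^4)$ such that $\sum_a\alpha_{j,a}^2\lesssim h_j$ and $\sum_{a\ne b}w_{j,ab}^2\lesssim h_j^2$.*
- *(d) Let $(a,b)$ be a uniform pair of distinct elements of $U$, independent of the run, and let $A\subseteq\{a,b\}$. Then*
$$\mathbb E(\sigma_j(A)-1)^2\lesssim s_j/n,\qquad \mathbb E\,\psi\Big(\prod_{j\in G}\sigma_j(A)\Big)\lesssim s_G/n .$$

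*Proof.* Part (a) follows from the definitions.

For (b), the copies are independent given $\tau$. So a product of conditional means over distinct players is the conditional mean of the product. Now take expectations and use the unconditional independence of the copies.

For (c), put $h_j=1-\ln\pi_j(\theta^j)$ and apply Lemma 8. To bound the moments, fix the copies of the other players. Then player $j$'s messages partition its possible copies into at most $2^{s_j}$ cells, and $\pi_j$ is the probability of the cell that occurs. Hence $\mathbb P[h_j>1+s]\le2^{s_j}e^{-s}$.

For (d), part (c) bounds the average of $\alpha_{j,a}^2$ over $a$ by $\lesssim h_j/n$. It bounds the average of $w_{j,ab}^2$ by $\lesssim\min(1,h_j^2/n^2)\le h_j/n$. This gives the first claim. By (b),
$$\mathbb E\,\psi\Big(\prod_{j\in G}\sigma_j(A)\Big)=-\sum_{j\in G}\mathbb E\ln\sigma_j(A)=\sum_{j\in G}\mathbb E\,\psi(\sigma_j(A)).$$
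The second claim now follows from (1) and (a). ∎

## 3 Lower Bound for Exact Noise

This section proves Theorem 1 and Corollary 2. Both follow from a correlation bound.

**Proposition 11.** *Consider a copy protocol with $|U|\ge n/2$ and all rates equal to $\gamma$. Let $(H_z)$ be $n\times n$ matrices with zero diagonal and entries in $[-2,2]$. Suppose $\mathbb E_z\|H_z\|\le\lambda n$, where $\frac1n\le\lambda\le\frac12$. Run the protocol on $z\oplus e_a\oplus e_b$, for a uniform $z$ and uniform distinct $a,b\in U$. Then*
$$|\mathbb E[o\cdot H_z(a,b)]|\lesssim\frac{\kappa}{\ln(1/\lambda)} .$$

By averaging over the coins, we may assume the protocol is deterministic. Draw a pinning triple $(R,a,b)$, and let $\omega$ be the noise bits of all players on $R$. Given $R$ and $\omega$, we have a copy protocol on $U\setminus R$. All notation from Section 2.3 refers to this protocol, with $y=z$.

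Let $Q$ be the experiment in which the input is $z$. Let $P$ be the experiment in which the input is $x=z\oplus e_a\oplus e_b$. Put $\ell_A=\sum_j\ln\sigma_j(A)$, so that $dP/dQ=e^{\ell_{ab}}$.

Call player $j$ *light* if $s_j\le\sqrt n$, and let $u_a=(\alpha_{j,a})_{j\text{ light}}$. Given $(z,R,\omega,\tau)$, both $\ell_a$ and $u_a$ depend on $a$ alone.

**Lemma 12 (Two Flips).** $\ \mathbb E_Q|\ell_{ab}-\ell_a-\ell_b+\langle u_a,u_b\rangle|\lesssim\kappa n^{-1/4}$.

*Proof.* Fix $z$, and put
$$c_j=w_{j,ab}-\alpha_{j,a}\alpha_{j,b}=\mathrm{Cov}(\xi^j_a,\xi^j_b\mid\tau,\omega).$$
Apply Lemma 9 with $Z=\tau$, $W_i=(N^{j'}_i)_{j'}$ and $X_i=\xi^j_i$. Lemma 10(d) gives $v(q)\lesssim s_j/n$. Since $|\xi^j_i|\le L$, we get $\mathbb Ec_j^2\lesssim s_j/n^2$, and so
$$\sum_j\mathbb Ec_j^2\lesssim\kappa/n. \tag{2}$$

We have $\sigma_j(ab)=\sigma_j(a)\sigma_j(b)+c_j$. By (1) and Lemma 10(a),
$$\left|\ln\frac{\sigma_j(ab)}{\sigma_j(a)\sigma_j(b)}-c_j\right|\lesssim c_j^2+|c_j|\,(|\alpha_{j,a}|+|\alpha_{j,b}|).$$
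Sum over $j$ and apply Cauchy–Schwarz, using (2) and Lemma 10(d). This gives
$$\mathbb E\Big|\ell_{ab}-\ell_a-\ell_b-\sum_jc_j\Big|\lesssim\kappa n^{-1/2}.$$

At most $\kappa\sqrt n$ players are not light. By (2) and Cauchy–Schwarz, the sum of $\mathbb E|c_j|$ over them is $\lesssim\kappa n^{-1/4}$.

For the light players, $\sum_jc_j+\langle u_a,u_b\rangle=\sum_jw_{j,ab}$. Parts (b) and (c) of Lemma 10 give
$$\mathbb E\Big(\sum_{j\text{ light}}w_{j,ab}\Big)^2=\sum_{j\text{ light}}\mathbb Ew_{j,ab}^2\lesssim\sum_{j\text{ light}}\frac{s_j^2}{n^2}\le\kappa n^{-1/2}.$$
Adding the three errors proves the lemma. ∎

Next we show that the terms of this approximation are small under $P$. Here it matters that the protocol does not know $z$.

**Lemma 13.** $\ \mathbb E_P\big[|\ell_{ab}|+|\ell_a|+|\ell_b|+\|u_a\|^2+\|u_b\|^2\big]\lesssim\kappa$.

*Proof.* The input $x$ is uniform and independent of $(R,a,b)$. Fix $x$, and let $\bar\sigma_j$ denote the ratios taken with $y=x$. Since $z\oplus e_a=x\oplus e_b$,
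$$\sigma_j(ab)=1/\bar\sigma_j(ab),\qquad\sigma_j(a)=\bar\sigma_j(b)/\bar\sigma_j(ab).$$
By Lemma 10(d) and (1), $\mathbb E_P|\sum_j\ln\bar\sigma_j(A)|\lesssim\kappa$ for each $A\subseteq\{a,b\}$. This bounds the first three terms.

Also $|\alpha_{j,a}|\le L^2(|\bar\sigma_j(b)-1|+|\bar\sigma_j(ab)-1|)$. Lemma 10(d) therefore bounds $\mathbb E_P\|u_a\|^2$, and $u_b$ is symmetric. ∎

*Proof of Proposition 11.* Let $t=\frac1{24}\ln(1/\lambda)$. Let $\chi_a$ indicate that $\ell_a\le t$ and $\|u_a\|^2\le t$. Define
$$\Psi_{ab}=\chi_a\chi_b\exp(\ell_a+\ell_b-\langle u_a,u_b\rangle)\le e^{3t}.$$

Suppose $\chi_a\chi_b=1$ and $\ell_{ab}\le3t$. Then $|e^{\ell_{ab}}-\Psi_{ab}|$ is at most $e^{3t}$ times the quantity in Lemma 12. In every other case it is at most $e^{\ell_{ab}}$, and by Lemma 13 these cases have $P$-probability $\lesssim\kappa/t$. Hence
$$\mathbb E_Q|e^{\ell_{ab}}-\Psi_{ab}|\lesssim e^{3t}\kappa n^{-1/4}+\kappa/t. \tag{3}$$

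Let $\Phi(u)=\bigoplus_{k\ge0}u^{\otimes k}/\sqrt{k!}$, so that $\langle\Phi(u),\Phi(u')\rangle=e^{\langle u,u'\rangle}$. Then
$$\Psi_{ab}=\big\langle\chi_ae^{\ell_a}\Phi(u_a),\ \chi_be^{\ell_b}\Phi(-u_b)\big\rangle,$$
and both vectors have squared norm at most $e^{3t}$. Therefore
$$\Big|\sum_{a,b\in U\setminus R}H_z(a,b)\Psi_{ab}\Big|\le n\,e^{3t}\|H_z\|.$$

Under $Q$, condition on $(z,R,\omega,\tau)$. This fixes $o$, and $(a,b)$ is still uniform over $\Omega(n^2)$ pairs. So $|\mathbb E_Q[o\,H_z(a,b)\Psi_{ab}]|=O(e^{3t}\lambda)$. Together with (3),
$$|\mathbb E_P[o\,H_z(a,b)]|\lesssim\kappa/t+e^{3t}\kappa\,(n^{-1/4}+\lambda).$$
Since $n^{-1/4}\le\lambda^{1/4}$ and $e^{3t}=\lambda^{-1/8}$, the right side is $\lesssim\kappa/\ln(1/\lambda)$. ∎

*Proof of Theorem 1.* Suppose the protocol uses at most $kn$ broadcasts, with $k$ a positive integer. Apply Lemma 7(a) with $K=2k$ and $p_0=p$. Then $|U|\ge n/2$, $L=2^{O(k)}$ and $\kappa=O(k)$.

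Take $H_z=F_z$ in Proposition 11, noting that $\lambda(f)\ge1/n$. The input $x=z\oplus e_a\oplus e_b$ is uniform, so
$$\tfrac13\le\mathbb E[o\,f(x)]\le\frac{2^{O(k)}}{\ln(1/\lambda(f))}.$$
Hence $k=\Omega(\log\log(1/\lambda(f)))$. ∎

*Proof of Corollary 2.* The upper bounds follow from Theorem 6. For the lower bounds we use the standard fact that an $m\times m$ random sign matrix, symmetric or not, has expected norm $O(\sqrt m)$ [Ver18].

**Random functions.** For a random $f$ and a fixed $z$, the entries of $F_z$ above the diagonal are independent uniform signs. So $\mathbb E_f\lambda(f)=O(n^{-1/2})$. By Markov's inequality, almost all $f$ have $\lambda(f)\le n^{-1/4}$.

**The quadratic polynomial.** Let $f$ be its $\pm1$ version. For $a\ne b$,
$$F_z(a,b)=f(z)\,f(z\oplus e_a)\,f(z\oplus e_b)\,(-1)^{a\cdot b}.$$
The matrix $((-1)^{a\cdot b})$ is a submatrix of a Hadamard matrix of order less than $2n$. Thus $\|F_z\|\le\sqrt{2n}+1$.

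**The determinant.** Let $n=m^2$ and $f=(-1)^{\det}$. Suppose $z$ is invertible with inverse $W$. For distinct positions $a=(i,j)$ and $b=(k,l)$, the matrix determinant lemma gives
$$\det(z\oplus e_a\oplus e_b)=(1+W_{ji})(1+W_{lk})+W_{jk}W_{li}.$$
Put $M_{jk}=(-1)^{W_{jk}}$ and $s_{ab}=(-1)^{(1+W_{ji})(1+W_{lk})}$. For bits $y,y'$ we have
$$(-1)^{yy'}=\tfrac12\big(1+(-1)^y+(-1)^{y'}-(-1)^{y+y'}\big).$$
So $F_z(a,b)=\frac12s_{ab}+H_z(a,b)$, where
$$H_z(a,b)=\tfrac12s_{ab}\,(M_{jk}+M_{li}-M_{jk}M_{li}).$$
Set $H_z=0$ on the diagonal, and also when $z$ is singular.

Each of the three matrices in the bracket is a reindexed tensor product, of norm at most $m\|M\|$. By the same identity for bits, $(s_{ab})$ is a combination of four rank-one sign matrices with coefficients $\pm\frac12$. So entrywise multiplication by it at most doubles a norm. Inversion permutes the invertible matrices, and hence $\mathbb E\|H_z\|=O(m^{3/2})=O(n^{3/4})$.

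A uniform $z$ is invertible with probability above $0.28$, and in that case $|F_z-H_z|\le\frac12$ entrywise. With $o(n\log\log n)$ broadcasts, Lemma 7 and Proposition 11 therefore give $\mathbb E[o\,f(x)]\le0.86+o(1)$. So the error is at least $0.07-o(1)$. But a constant number of repetitions reduces error $\frac13$ to $0.06$, which proves the bound. ∎

**Remark.** Suppose each query may be any Boolean function of a fresh $p$-noisy copy of $x$. Such an algorithm is a copy protocol with $U=[n]$, $\gamma=\min(p,\frac18)$ and one player per query. Here $L$ is constant, so Proposition 11 shows that the functions in Corollary 2 need $\Omega(n\log n)$ queries.

## 4 Lower Bound for Semi-Random Noise

This section proves Theorem 3. We first describe the rates, which depend only on the speaking order and on the adversary's coins.

Put $B=n^{1/7}$. Each player with $s_j>B$ forms a group alone. Pack the other players greedily into *light groups* with $s_G\le2B$, all but one of which have $s_G\ge B$. There are $O(\kappa n/B)$ groups in total.

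For each group $G$ and each $i\in U$, independently draw $\zeta^G_i$ from the density
$$\varphi(s)=\frac2\gamma\cos^2\frac{\pi s}\gamma,\qquad|s|\le\gamma/2 .$$
Every player in $G$ has rate $\gamma+\zeta^G_i$ at coordinate $i$. The density is even and vanishes at the endpoints. Its score $\varsigma=-\varphi'/\varphi$ satisfies $\mathbb E\varsigma^2=(2\pi/\gamma)^2\lesssim1$.

Let $\mathrm{err}(y)$ be the probability, with these random rates, that the output on input $y$ differs from $f(y)$. For a nonempty $V\subseteq\{0,1\}^n$, let $g(z,a)$ indicate that $z$ and $z\oplus e_a$ both lie in $V$ and have different values of $f$.

**Proposition 14.** *Let $|U|\ge n/2$, and let $z\in V$ and $a\in U$ be uniform and independent. Then*
$$\mathbb E\Big[g(z,a)\big(1-\mathrm{err}(z)-\mathrm{err}(z\oplus e_a)\big)\Big]\lesssim\sqrt{\kappa/\ln n}.$$

The left side is affine in the error probabilities, so we may assume the protocol is deterministic. Put $T=n^{1/100}$. We may assume $T\ge L$, since otherwise the bound is trivial.

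Draw a pinning triple $(R,a,b)$. Let $Q$ be the law of $(\zeta,\tau)$ on input $z$, and let $P_A$ be the law after flipping $A\subseteq U\setminus R$. Because $\varphi$ is even, the transcript under $P_A$ is distributed as in a run on $z\oplus e_A$.

The notation of Section 2.3 now refers to $y=z$ and the rates given by $\zeta$. No noise bits are fixed. Put
$$r^G_A=\prod_{j\in G}\sigma_j(A),\qquad\text{so that}\qquad \frac{dP_A}{dQ}=\prod_Gr^G_A .$$

Write $\langle\cdot\rangle$ for expectation under $Q$ given $\tau$ and the values $\zeta_R$ of all groups on $R$. The likelihood factors over the groups, so the vectors $\zeta^G$ are independent under $\langle\cdot\rangle$. Define
$$\rho^G_A=\langle r^G_A\rangle,\qquad\rho_A=\prod_G\rho^G_A,\qquad X^G_a=\min(r^G_a,T).$$
Then $\rho_A$ is the likelihood ratio of $(\tau,\zeta_R)$ between $P_A$ and $Q$.

The first lemma shows that the inner product term of Lemma 12 has disappeared, in the direction we need.

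**Lemma 15.** *For every $z$ there are random variables $\eta_G\ge0$ such that*
$$\langle X^G_a\rangle\langle X^G_b\rangle\le\rho^G_{ab}+\eta_G,\qquad\sum_G\mathbb E_Q\,\eta_G\lesssim T^2\kappa n^{-1/14}.$$

*Proof.* Fix a group $G$ and drop the superscript. Let $\pi_G=\prod_{j\in G}\pi_j$, which is a polynomial in the group's common rates. Put
$$\alpha_a=\frac{\Delta\,\partial_a\pi_G}{\pi_G}=\sum_{j\in G}\alpha_{j,a},\qquad w=\frac{\Delta^2\partial_a\partial_b\pi_G}{\pi_G}=\sum_{j\in G}w_{j,ab}+\sum_{j\ne j'\in G}\alpha_{j,a}\alpha_{j',b}.$$

**The leading term.** The posterior density of $\zeta_{U\setminus R}$ is proportional to $\pi_G\prod_i\varphi(\zeta_i)$. Integration by parts gives
$$\langle\alpha_a\rangle=\Delta\langle\varsigma(\zeta_a)\rangle,\qquad\langle w\rangle=\Delta^2\langle\varsigma(\zeta_a)\varsigma(\zeta_b)\rangle.$$
So $c_G:=\langle w\rangle-\langle\alpha_a\rangle\langle\alpha_b\rangle$ is $\Delta^2$ times the posterior covariance of two scores.

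Apply Lemma 9 with $Z=\tau$, $W_i=(\zeta^{G'}_i)_{G'}$ and $X_i=\varsigma(\zeta^G_i)$. By Jensen's inequality and Lemma 10(b),(d),
$$v(q)\le\Delta^{-2}\,\mathbb E\alpha_b^2=\Delta^{-2}\sum_{j\in G}\mathbb E\alpha_{j,b}^2\lesssim s_G/n .$$
Hence $\mathbb E|c_G|\lesssim\sqrt{s_G}/n$. Cauchy–Schwarz over the groups gives
$$\sum_G\mathbb E|c_G|\lesssim\kappa/\sqrt B=\kappa n^{-1/14}. \tag{4}$$

If $G$ is a single player, then $X_a=r_a=1+\alpha_a$ and $r_{ab}=1+\alpha_a+\alpha_b+w$. So $\eta_G=|c_G|$ works. From now on let $G$ be light.

**Pointwise estimates.** With sums over $j\in G$, put
$$\varepsilon_a=\sum_j|\alpha_{j,a}|,\qquad\varepsilon_{ab}=\sum_j|w_{j,ab}|,$$
$$\Theta=\varepsilon_a\varepsilon_b(\varepsilon_a+\varepsilon_b)+\varepsilon_{ab}(\varepsilon_a+\varepsilon_b+\varepsilon_{ab}).$$
We claim that
$$|X_a-1|\le T\varepsilon_a,\qquad|X_a-1-\alpha_a|\le2T\varepsilon_a^2, \tag{5}$$
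$$X_a+X_b-1+w-r_{ab}\le O(LT\Theta). \tag{6}$$

If $\varepsilon_a\le1$, then $X_a=r_a=\prod_j(1+\alpha_{j,a})$, and (5) follows by expanding the product. If $\varepsilon_a>1$, it follows from $0\le X_a\le T$. For (6) there are three cases.

- *All of $\varepsilon_a,\varepsilon_b,\varepsilon_{ab}$ are at most $1$.* Expand $r_{ab}=\prod_j(1+\alpha_{j,a}+\alpha_{j,b}+w_{j,ab})$ and subtract $r_a+r_b-1+w$. The remaining monomials are dominated by the corresponding terms of $\exp(\varepsilon_a+\varepsilon_b+\varepsilon_{ab})$, which sum to $O(\Theta)$.
- *$\varepsilon_a>1$, or symmetrically $\varepsilon_b>1$.* The ratio $\sigma_j(ab)/\sigma_j(a)$ is positive and at least $1-L(|\alpha_{j,b}|+|w_{j,ab}|)$. So $r_{ab}\ge X_a-LT(\varepsilon_b+\varepsilon_{ab})$. Also $X_b-1\le T\varepsilon_b$ and $|w|\le\varepsilon_a\varepsilon_b+\varepsilon_{ab}$. Each of $\varepsilon_b$, $\varepsilon_a\varepsilon_b$ and $\varepsilon_{ab}$ is at most $\Theta$.
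- *Only $\varepsilon_{ab}>1$.* Since $r_{ab}\ge0$, the left side of (6) is $O(\varepsilon_{ab})=O(\Theta)$.

**The remainder.** Write
$$\langle X_a\rangle\langle X_b\rangle=\langle X_a+X_b-1\rangle+\langle X_a-1\rangle\langle X_b-1\rangle.$$
Apply (6) to the first term and (5) to the second. This shows that we may take
$$\eta_G=|c_G|+O(LT^2)\Big(\langle\Theta\rangle+\langle\varepsilon_a^2\rangle\langle\varepsilon_b\rangle+\langle\varepsilon_a\rangle\langle\varepsilon_b^2\rangle\Big).$$

Let $h=\sum_{j\in G}h_j\ge|G|$. Lemma 10(c), with Cauchy–Schwarz and Minkowski's inequality, gives
$$\sum_a\varepsilon_a^2\lesssim h^2,\qquad\sum_{a\ne b}\varepsilon_{ab}^2\lesssim h^4,\qquad\mathbb Eh^4=O(B^4).$$
Under $Q$ and given $R$, the pair $(a,b)$ is independent of $(\zeta,\tau)$. So the average over $(a,b)$ of the bracket in $\eta_G$ is $\lesssim\langle h^4\rangle n^{-3/2}$.

Summing over the $O(\kappa n/B)$ light groups, these terms contribute $\lesssim T^2\kappa B^3n^{-1/2}=T^2\kappa n^{-1/14}$. Together with (4), this proves the lemma. ∎

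We now truncate the full likelihood ratio. Let $\mathcal E_a$ be the event that $\rho_a\le T$ and that $\rho^G_a\ge1/T$ for all $G$. Put
$$\tilde\rho_a=\mathbf 1_{\mathcal E_a}\prod_G\langle X^G_a\rangle,\qquad\delta_a=1-\mathbb E_Q[\tilde\rho_a\mid z,R,a].$$
Then $0\le\tilde\rho_a\le\min(\rho_a,T)$, and so $\delta_a\ge0$.

**Lemma 16.** $\ \mathbb E[g(z,a)\,\delta_a]\lesssim\kappa/\ln n$.

*Proof.* By independence of the groups under $\langle\cdot\rangle$,
$$1-\delta_a=\mathbb E_Q\Big[\mathbf 1_{\mathcal E_a}\prod_GX^G_a\ \Big|\ z,R,a\Big].$$
Thus $\delta_a$ is at most the $P_a$-probability of the *bad event* that one of $r^G_a$, $\rho^G_a$, $\rho_a$ lies outside $[1/T,T]$.

The map $(z,a)\mapsto(z\oplus e_a,a)$ is a measure-preserving involution of the set $\{g=1\}$. It therefore suffices to fix $x=z\oplus e_a$ and bound the probability of the bad event on average over $(R,a)$.

Now $P_a$ is a run on $x$ whose rates are independent of $a$. Flipping is an involution, so $1/r^G_a=\prod_{j\in G}\bar\sigma_j(a)$, where $\bar\sigma_j$ is taken with $y=x$. Lemma 10(d) gives
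$$\sum_G\mathbb E\,\psi(1/r^G_a)\lesssim\kappa,\qquad\mathbb E\,\psi\Big(\prod_G1/r^G_a\Big)\lesssim\kappa .$$

Under $P_a$ and given $(\tau,\zeta_R)$, the conditional means of $1/r^G_a$ and $\prod_G1/r^G_a$ are $1/\rho^G_a$ and $1/\rho_a$. By convexity of $\psi$, the same two bounds hold for these means.

Outside $[1/T,T]$ we have $\psi\ge\ln T-1=\Omega(\ln n)$. Markov's inequality and a union bound finish the proof. ∎

*Proof of Proposition 14.* Put $x_G=\langle X^G_a\rangle\langle X^G_b\rangle$. On $\mathcal E_a\cap\mathcal E_b$, for every $G$,
$$\prod_{G'\ne G}x_{G'}\le\frac{\rho_a}{\rho^G_a}\cdot\frac{\rho_b}{\rho^G_b}\le T^4 .$$
Replace the factors $x_G$ by $\min(x_G,\rho^G_{ab})$ one at a time. By Lemma 15, the step for $G$ lowers the product by at most $T^4\eta_G$. Hence
$$\tilde\rho_a\tilde\rho_b\le\rho_{ab}+T^4\sum_G\eta_G .$$
Condition on $(z,R,a,b)$. Since $\mathbb E_Q\rho_{ab}=1$,
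$$\mathbb E_Q[(\tilde\rho_a-1)(\tilde\rho_b-1)]\le\delta_a+\delta_b+T^4\sum_G\mathbb E_Q\,\eta_G .$$

Let $Y$ be the average of $g(z,a)(\tilde\rho_a-1)$ over $a\in U\setminus R$. Expand $Y^2$, and use $g\in\{0,1\}$ together with Lemmas 15 and 16. This gives
$$\mathbb E_QY^2\lesssim\frac{T^2}n+\frac\kappa{\ln n}+T^6\kappa n^{-1/14}\lesssim\frac\kappa{\ln n},$$
because $\frac6{100}<\frac1{14}$.

Let $\mathcal O$ be the event that the output equals $f(z)$. When $g(z,a)=1$, this output is wrong for $z\oplus e_a$. Since $\tilde\rho_a\le\rho_a$,
$$\mathbb E[g\cdot\mathrm{err}(z\oplus e_a)]\ge\mathbb E_Q[g\,\tilde\rho_a\mathbf 1_{\mathcal O}]=\mathbb E[g\,(1-\mathrm{err}(z))]+\mathbb E_Q[Y\mathbf 1_{\mathcal O}].$$
The last term has absolute value at most $(\mathbb E_QY^2)^{1/2}\lesssim\sqrt{\kappa/\ln n}$. ∎

*Proof of Theorem 3.* The upper bound is Theorem 6.

For the lower bound, let $V$ be the vertex set of the given subgraph. Suppose the protocol uses at most $kn$ broadcasts, with $k$ a positive integer. Apply Lemma 7(b) with $K=\lceil2k/c\rceil$ and $p_0=p/2$. At most $cn/2$ coordinates lie outside $U$, so $|U|\ge n/2$ and $\mathbb E\,g(z,a)\ge c/2$.

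For every value of $\zeta$, the copy protocol simulates a legal adversary. Hence $\mathrm{err}(y)\le\frac13$ for all $y$. Since $L=2^{O(k)}$ and $\kappa=O(k)$, Proposition 14 gives
$$\frac c6\le\frac{2^{O(k)}}{\sqrt{\ln n}} .$$
Thus $k=\Omega(\log\log n)$. ∎

## 5 Discussions

**Characterizing Linear Protocols.** Both of our criteria are sufficient conditions for a superlinear lower bound. We do not have a characterization of the functions computable with $O(n)$ broadcasts under either kind of noise.

**Weaker Adversaries.** The adversary in Section 4 looks at the execution to see whether a broadcast depends on the speaker's input. We do not know whether parity remains hard when each link has an unknown noise rate that is fixed in advance.

**Semi-Random Sorting.** Theorem 3 shows that semi-random noise can change the order of growth of the complexity in the broadcast model. It does not answer the question of [GX23], whether such noise changes the leading constant for sorting with pairwise comparisons.
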